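\documentclass{amsart}

\usepackage{amssymb}

\numberwithin{equation}{subsection}

\newtheorem{theorem}{Theorem}[section]

\newcommand{\bd}{\mathbf d}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fM}{\mathfrak M}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bF}{\mathbf F}

\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}

\title{Connected components of Kisin varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $p$ be a prime and $k$ an algebraic closure of $\bF_p$. Put $F=k((u))$ and
$\fo=k[[u]]$, and fix positive integers $n,e,f$. A \emph{$\varphi$-module} is
a direct sum $M=\bigoplus_{j\in\bZ/f}M_j$ of $n$-dimensional $F$-vector
spaces, together with maps $\Phi:M_{j-1}\to M_j$ that carry bases to bases and
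are semilinear for the substitution $a(u)\mapsto a(u^p)$. A \emph{lattice} in
$M$ is a sum $L=\bigoplus L_j$ of $\fo$-lattices, and $\Phi L$ denotes the
lattice generated by the image of~$L$.

A \emph{Hodge type} is a family $\bd=(d_{j,i})$ of integers between $0$ and
$n$, indexed by $j\in\bZ/f$ and $1\le i\le e$. Put
$\mu_j=\sum_i\omega_{d_{j,i}}$, where $\omega_d=(1^d,0^{n-d})$. The
\emph{Kisin variety} is the reduced projective scheme
\[
C=\{L:\ \Phi L\subset L,\ \inv(L_j/(\Phi L)_j)\le\mu_j\text{ for all }j\},
\]
where $\inv$ is the list of exponents of the elementary divisors and $\le$ is
the dominance order.

These varieties come from Kisin's work on modularity \cite{kisin09}; see also
\cite{pr09}. Let $K$ be an extension of $\bQ_p$ with ramification index $e$
and residue degree~$f$. An $n$-dimensional mod $p$ representation $V$ of the
Galois group $G_K$ gives rise to a $\varphi$-module, and $C$ parametrizes the
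finite flat models of $V$ of Hodge type~$\bd$. For odd $p$, Kisin showed that
the connected components of $C$ correspond to the irreducible components of the
flat deformation ring of $V$ of that Hodge type. This raised the problem of
finding the components of~$C$. Kisin conjectured \cite[(2.4.16)]{kisin09}
that, when $V$ has only scalar endomorphisms, a component is determined by the
ranks of the \'etale and multiplicative parts of its models.

For $n=2$ the problem was treated by Kisin, Gee \cite{gee06}, Imai
\cite{imai10} and Hellmann \cite{hellmann11}. Chen and Nie \cite{cn22} studied
irreducible $V$ of any dimension. They proved that $C$ is connected when $n=3$
and $f=1$, and for certain special Hodge types, but they also found
counterexamples to the conjecture. In this paper we determine the components
for every tamely ramified $V$, with no restriction on $n$, $K$ or~$\bd$. We
also show that tameness cannot be dropped.

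To state the answer we need a little notation. Call $M$ \emph{tame} if it
comes from a tamely ramified representation; this is so for all semisimple
representations. The action of inertia is then recorded by a multiset $\tau(M)$
of $n$ elements of $\bQ/\bZ$, the \emph{type} of $M$ (see \ref{tame}). If $z$
is a multiset of $n$ rational numbers, let $\delta_d(z)$ be the result of
subtracting $1$ from each of its $d$ largest entries. Put
\[
T_j(z)=\delta_{d_{j,e}}\cdots\delta_{d_{j,1}}(pz),\qquad
T=T_f\circ\dots\circ T_1,
\]
and let $\Fix$ be the set of $z$ such that $T(z)=z$ and $z$ reduces to
$\tau(M)$ modulo~$\bZ$. The entries of such a $z$ lie between $0$ and
$e/(p-1)$, so $\Fix$ is a finite set that can be listed by inspection.

\begin{theorem}\label{thm.comp}
Let $M$ be tame. There is a natural surjection $\pi_0(C)\to\Fix$, whose fibers
are the explicit finite sets \eqref{fiber}. It is a bijection if any two
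composition factors of $M$ with the same type are isomorphic, for example if
$M$ is irreducible or trivial.
\end{theorem}

The answer becomes simpler when $K$ is very ramified. For $0\le b\le n$ let
\[
h_{j,b}=\sum_i\max(0,d_{j,i}+b-n)
\]
be the sum of the $b$ smallest entries of $\mu_j$. For $L\in C$ the operator
$\Psi_b=u^{-h_{j,b}}\bigwedge^b\Phi$ maps $\bigwedge^bL_{j-1}$ into
$\bigwedge^bL_j$. The \emph{contact set} of $L$ consists of the $b$ with
$0<b<n$ for which $\Psi_b$ is not nilpotent modulo~$u$. Invariants of this
kind, defined by means of Harder--Narasimhan polygons, were introduced by Levin
and Wang-Erickson \cite{lwe20}. Say that $\bd$ is \emph{large} if for every
value $d$ occurring in $\bd$ with $0<d<n$, there is a $j$ such that
$d_{j,i}=d$ for at least $n^3p^f$ indices~$i$.

\begin{theorem}\label{thm.large}
Suppose that $M$ is tame, that its composition factors are all isomorphic, and
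that $\bd$ is large. Then two points of $C$ lie in the same connected component
if and only if they have the same contact set. If $M$ is irreducible, then $C$
is connected or empty.
\end{theorem}

Thus for irreducible representations Kisin's conjecture does hold for large
Hodge types. Since every Hodge type becomes large over a suitable extension of
$K$, we also obtain a result with no hypothesis on the residual
representation. For $n=2$ it is the distinction between ordinary and
non-ordinary representations that underlies \cite{kisin09,gee06}.

\begin{theorem}\label{thm.galois}
Let $p$ be odd, and let $\rho,\rho':G_K\to GL_n(\bar\bZ_p)$ be Barsotti--Tate
representations with the same Hodge type. The following are equivalent.
\begin{enumerate}
\item Over some finite extension of $K$, both have trivial reduction and they
lie on the same irreducible component of the framed flat deformation ring.
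\item The Newton polygons of $\rho$ and $\rho'$ meet the Hodge polygon above
the same integers.
\end{enumerate}
\end{theorem}

Our method is taken from the work of Goresky, Kottwitz and MacPherson on
affine Springer fibers \cite[\S3]{gkm06}. They cut the fiber by the orbits of a
parahoric subgroup chosen to fit the given element. They then climb the
Moy--Prasad filtration, finding at each step a linear equation that is always
solvable. We use the parahoric subgroup attached to a norm on $M$ that is
compatible with $\Phi$. The linear equations are now solvable because $\Phi$
multiplies depth by~$p$. We apply this to the variety $\tilde C$ of chains
\[
\Phi L=L^0\subset L^1\subset\dots\subset L^e=L,\qquad
uL^i\subset L^{i-1},\qquad \dim L^i_j/L^{i-1}_j=d_{j,i},
\]
which is the analogue for $C$ of the splitting models of \cite{pr05}.

\begin{theorem}\label{thm.pave}
If $M$ is tame and semisimple, then $\tilde C$ is paved by affine spaces.
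\end{theorem}

When $M$ is irreducible our parahoric subgroup is an Iwahori subgroup. In that
case the strata below are the semi-module strata of Chen and Nie \cite{cn22},
and both the paving and the idea of counting its zero-dimensional cells go back
to their paper. What is new here is the treatment of reducible $M$, the
description by the map $T$, and Theorems \ref{thm.large} and
\ref{thm.galois}. Other closely related works are Imai's computation of the
zeta function for $n=2$ \cite{imai11} and Caruso's dimension estimates for
trivial $M$ \cite{caruso17}.

We do not describe $\pi_0(C)$ for wildly ramified $V$. Our last result
explains why no description of the above kind should be expected there.

\begin{theorem}\label{thm.wild}
Let $p$ be odd. Every projective variety over $k$ is isomorphic to an open and
closed subvariety of some Kisin variety with $f=1$.
\end{theorem}

\section{Varieties of closed chains}\label{sec.chains}
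All varieties are reduced, but need not be irreducible. An \emph{iterated
affine bundle} is a composite of torsors under vector bundles. If its base is
an affine space then so is its total space, since vector bundles on affine
space are trivial.

\subsection{The set-up}\label{setup}
Let $H$ be the group of units of a finite-dimensional $k$-algebra. Let
$I_1\supset\dots\supset I_{s+1}=0$ be two-sided ideals with
$I_1I_t+I_tI_1\subset I_{t+1}$, and put $N_t=1+I_t$ and $N=N_1$. Then
$\fn_t=N_t/N_{t+1}$ is a representation of $H/N$.

We consider homogeneous spaces $X$ of $H$ in which the stabilizers are the unit
groups of subalgebras. For $x\in X$ let $\fn_t(x)\subset\fn_t$ be the image of
the stabilizer of $x$ in~$N_t$. It is a linear subspace, and depends only on
the $N$-orbit of~$x$. As in \cite[\S3]{gkm06}, the map
$N_{t+1}\backslash X\to N_t\backslash X$ is a torsor under the vector bundle
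with fibers $\fn_t/\fn_t(x)$.

Suppose we are given such spaces $X_0,\dots,X_r$ and $E_1,\dots,E_r$, with
equivariant maps $X_{i-1}\leftarrow E_i\to X_i$. We think of a point of $E_i$
as an edge with an initial and a final vertex. Suppose also that $\Phi$ is an
endomorphism of $H$ that preserves each $N_t$ and acts linearly on $\fn_t$, and
that $\Phi:X_r\to X_0$ is a morphism with $\Phi(hx)=\Phi(h)\Phi(x)$.

Let $S$ be the variety of chains $(y_1,\dots,y_r)\in\prod E_i$ in which $y_i$
runs from $x_{i-1}$ to $x_i$, for vertices $x_i\in X_i$ satisfying
$x_0=\Phi(x_r)$. Define $S_t$ in the same way, using $N_t\backslash E_i$ and
$N_t\backslash X_i$. Then $S_{s+1}=S$, and we write $\bar S$ for $S_1$.

\subsection{Analysis of $S_{t+1}\to S_t$}\label{climb}
\emph{Assume that $1-\Phi$ is invertible on every $\fn_t$. Then $S\to\bar S$ is
an iterated affine bundle, of relative dimension}
\begin{equation}\label{reldim}
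\sum_{i=1}^r\bigl(\dim Ny_i-\dim Nx_{i-1}\bigr).
\end{equation}

To see this, take a point of $S_t$. Its lifts to
$\prod N_{t+1}\backslash E_i$ form a torsor under
$\bigoplus\fn_t/\fn_t(y_i)$. A lift provides two candidates for each of the
vertices $x_0,\dots,x_{r-1}$. They agree modulo $N_t$, so they have a
difference in $\fn_t/\fn_t(x_i)$, and the lift lies in $S_{t+1}$ exactly when
all the differences vanish. The differences are affine-linear functions of the
lift, with linear part
\begin{equation}\label{linear}
\begin{aligned}
\bigoplus_{i=1}^r\fn_t/\fn_t(y_i)&\to\bigoplus_{i=1}^r\fn_t/\fn_t(x_{i-1}),\\
(\xi_i)&\mapsto(\xi_1-\Phi\xi_r,\ \xi_2-\xi_1,\ \dots,\ \xi_r-\xi_{r-1}).
\end{aligned}
\end{equation}
The same formula defines an endomorphism of $\fn_t^r$. It is bijective, because
an element of its kernel has all $\xi_i$ equal and fixed by~$\Phi$. Hence
\eqref{linear} is a surjection of vector bundles on $S_t$, and $S_{t+1}\to S_t$
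is a torsor under its kernel. Adding the ranks over $t$ gives \eqref{reldim}.

\subsection{The varieties $Y(g)$}\label{defY}
Two partial flags in $k^m$ are \emph{compatible} if their union is a flag. Let
$J_0,\dots,J_r$ be subsets of $\{1,\dots,m-1\}$ with $J_0=J_r$, and let
$g\in GL_m(k)$. We denote by $Y(g)$ the projective variety of sequences
$(P_0,\dots,P_r)$ such that $P_i$ is a flag whose set of dimensions is $J_i$,
consecutive flags are compatible, and $P_0=gP_r$. These varieties play the part
of the Hessenberg varieties of \cite{gkm06}.

Write $J=\bigcap J_i=\{a_1<\dots<a_{l-1}\}$, and put $a_0=0$, $a_l=m$. Let
$\Pi(g,J)$ be the set of ways to divide the multiset of eigenvalues of $g$ into
an ordered list of multisets of sizes $a_1-a_0,\dots,a_l-a_{l-1}$.

\subsection{Components of $Y(g)$}\label{compY}
\emph{There is a natural bijection $\pi_0(Y(g))\to\Pi(g,J)$.}

Indeed, the subspaces with dimension in $J$ are the same in all the $P_i$, so
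they form a $g$-stable flag. The eigenvalues of $g$ on its graded pieces give a
locally constant map $Y(g)\to\Pi(g,J)$. A $g$-stable complete flag determines a
point of $Y(g)$, in which all the $P_i$ are extracted from that flag. We call
such a point \emph{constant}. The constant points show that our map is
surjective.

Next we check that every component contains a constant point. Let $Y\to GL_m$
be the family with fibers $Y(g)$. The variety $Y$ is irreducible: the sequences
of compatible flags form a tower of bundles with flag varieties as fibers, and
then $g$ ranges over a coset of a parabolic subgroup. So in the Stein
factorization $Y\to Z\to GL_m$ the variety $Z$ is irreducible. The constant
points form a closed subset of $Y$ that maps onto $GL_m$. Its image in $Z$ is
closed and has the dimension of $Z$, so it is all of~$Z$, as required.

The $g$-stable complete flags on which the eigenvalues appear in a given order
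form a product of Springer fibers, which is connected \cite{spaltenstein76}. It
remains to show that we stay in the same component of $Y(g)$ when we exchange
distinct eigenvalues in positions $a$ and $a+1$, where $a\notin J$. Choose $i$
with $a\notin J_i$, and let $Q$ be a $g$-stable complete flag. The complete
flags $Q'$ that agree with $Q$ outside dimension $a$ form a projective line,
which contains a second $g$-stable flag with the two eigenvalues exchanged.
Extract $P_0,\dots,P_i$ from $gQ'$, and $P_i,\dots,P_r$ from $Q'$. The two
prescriptions for $P_i$ agree, so we get a map $\mathbf P^1\to Y(g)$ joining
the two constant points.

\subsection{Paving of $Y(g)$}\label{paveY}
\emph{If $g$ is diagonalizable, then $Y(g)$ is paved by affine spaces.}

Order the eigenspaces of $g$, and let $H$ be the stabilizer of the flag of their
partial sums. Stratify $Y(g)$ by the $H$-orbits of the $P_i$. These determine
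the orbits of the pairs $(P_{i-1},P_i)$, so each stratum is a variety $S$ as in
\ref{setup}, with $N$ the unipotent radical of $H$ and $\Phi$ conjugation
by~$g$. The eigenvalues of $\Phi$ on $\fn_t$ are ratios of distinct eigenvalues
of $g$, so \ref{climb} applies. The base $\bar S$ is a product of varieties of
the form $Y(1)$, one for each eigenspace. It is therefore enough to treat
$g=1$.

In that case the projection to $P_0$ is $GL_m$-equivariant, hence trivial over
each Schubert cell. Its fiber consists of the sequences that begin and end at a
fixed flag. Stratify the fiber by the orbits of a Borel subgroup $H$ fixing
that flag. Now $X_0$ and $X_r$ are points, so we may apply \ref{climb} with
$\Phi$ the trivial homomorphism. Since $\bar S$ is a point, each stratum is an
affine space.

\section{Tame $\varphi$-modules}

\subsection{Description by gradings}\label{tame}
Let $\bar M=\bigoplus\bar M(j,r)$ be a finite-dimensional $k$-vector space
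graded by $(j,r)\in\bZ/f\times\bZ_{(p)}/\bZ$, with
$\sum_r\dim\bar M(j,r)=n$ for each~$j$. Let $\theta$ be an automorphism that
carries $\bar M(j,r)$ onto $\bar M(j+1,pr)$. Let $M_j$ be the space of Laurent
series $\sum_tv_tu^t$ with $t\in\bZ_{(p)}$ and $v_t\in\bar M(j,t)$, and put
\[
\Phi\Bigl(\sum v_tu^t\Bigr)=\sum\theta(v_t)u^{pt}.
\]
The tame $\varphi$-modules are those of this form. Indeed, a tame
representation $V$ of the Galois group of $\bF_{p^f}((u))$ is split by a field
$\bF_q((u^{1/m}))$ with $p\nmid m$. Fontaine's functor \cite{fontaine90}
attaches to it the module $(V\otimes_{\bF_p}\bF_q((u^{1/m})))^{\Gal}$, which is
graded by the powers of~$u$.

The type $\tau(M)$ is the multiset in which $r$ has multiplicity
$\dim\bar M(0,r)$. Consider an orbit $o$ of the permutation
$(j,r)\mapsto(j+1,pr)$, of length $l$. The spaces $\bar M(j,r)$ with
$(j,r)\in o$ have a common dimension $m_o$, and we write $g_o$ for the
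automorphism $\theta^l$ of one of them. The composition factors of $M$ (or of
$V$) correspond to the pairs consisting of an orbit $o$ and an eigenvalue of
$g_o$, and two factors have the same type when they have the same~$o$. The
module is semisimple when all the $g_o$ are diagonalizable.

\subsection{Adapted bases}\label{adapted}
The \emph{degree} of a non-zero element $\sum v_tu^t$ is the least $t$ with
$v_t\ne0$, and this $v_t$ is its \emph{leading coefficient}. A basis of $M_j$
is \emph{adapted} if its leading coefficients form a basis of
$\bigoplus_r\bar M(j,r)$.

Let $L\subset L'\subset u^{-1}L$ be lattices in $M_j$. Then $L$ has an adapted
basis $v_1,\dots,v_n$ such that $L'$ is spanned by the $u^{-\epsilon_a}v_a$,
for suitable $\epsilon_a\in\{0,1\}$. To find one, choose a basis of $L/uL$ that
is compatible both with the subspace $uL'/uL$ and with the filtration by
degree. Lift each of its vectors to an element of the largest possible degree.
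A relation among the leading coefficients would allow us to lift a
combination of basis vectors of one degree to an element of higher degree, so
there is none.

The multiset $z(L)$ of degrees of the $v_a$ is the \emph{position} of~$L$. For
each $t$ let $\bar L(t)\subset\bar M(j,t)$ be the space of coefficients of
$u^t$ in the elements of $L$ of degree at least~$t$. It is spanned by the
leading coefficients of the $v_a$ whose degree lies in $t-\bZ_{\ge0}$. As $t$
runs through a class $r$ modulo $\bZ$, these spaces form a flag in
$\bar M(j,r)$, whose dimensions determine and are determined by the entries of
$z(L)$ in that class. The number of $a$ with $\deg v_a=t$ and $\epsilon_a=1$ is
$\dim\bar L'(t-1)-\dim\bar L(t-1)$, so it depends only on $z(L)$ and $z(L')$.

\subsection{The parahoric subgroup}\label{parahoric}
Let $H$ be the group of $F$-linear automorphisms of $M$ that preserve each
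$M_j$ and preserve degrees. For $t>0$ let $H_t$ be the subgroup of those $h$
for which $h-1$ raises degrees by at least $t$. These groups form the
Moy--Prasad filtration of~$H$. Their union $N$ satisfies
$H/N=\prod GL(\bar M(j,r))$.

Two adapted bases with the same degrees differ by an element of $H$, and by an
element of $N$ if they also have the same leading coefficients. Therefore the
lattices of a given position form one $H$-orbit, and so do the pairs
$L\subset L'\subset u^{-1}L$ of given positions. The quotient of the first
orbit by $N$ is the variety of the flags in \ref{adapted}. The quotient of the
second is the variety of pairs of flags with
$\bar L(t)\subset\bar L'(t)\subset\bar L(t+1)$. Since the dimensions are fixed,
this just says that the flags are compatible.

Finally, define an endomorphism $\Phi$ of $H$ by $\Phi(h)\Phi(v)=\Phi(hv)$. The
map $\Phi$ on $M$ takes adapted bases to adapted bases and multiplies degrees
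by~$p$. It follows that
\begin{equation}\label{depth}
\Phi(H_t)\subset H_{pt},\qquad z((\Phi L)_j)=p\,z(L_{j-1}),
\end{equation}
and that the flags of $\Phi L$ are the images under $\theta$ of the flags
of~$L$.

\section{Kisin varieties in the tame case}
In this section and the next $M$ is tame.

\subsection{Passage to $\tilde C$}
The map $\tilde C\to C$ is proper, and its fibers are fibers of the convolution
morphism attached to the minuscule coweights $\omega_{d_{j,i}}$. That morphism
is birational onto a Schubert variety, which is normal (see \cite{pr03,pr05}).
Its fibers are therefore non-empty and connected, and
$\pi_0(\tilde C)=\pi_0(C)$.

\subsection{The strata}\label{strata}
Stratify $\tilde C$ by the positions $z^i_j=z(L^i_j)$, that is, by the
$H$-orbits of the lattices $L^i$. There are finitely many strata, and they can
be ordered so that each initial union is closed. Each stratum is a variety $S$
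as in \ref{setup}, with vertices $L^i$ and edges $(L^{i-1},L^i)$. (Here we
replace $H$ by a quotient $H/H_t$ through which it acts on the orbits in
question.) By \eqref{depth}, $\Phi$ acts as zero on each graded piece of the
filtration of~$N$. So \ref{climb} shows that $S\to\bar S$ is an iterated affine
bundle.

Let us compute its relative dimension $c$. Choose a basis $v_a$ as in
\ref{adapted} for the pair $L^{i-1}_j\subset L^i_j$. The stabilizer of
$L^{i-1}_j$ in $N$ acts on $u^{-1}L^{i-1}_j/L^{i-1}_j$ through the unipotent
radical of the stabilizer of the degree filtration. The orbit of the subspace
$L^i_j/L^{i-1}_j$ has dimension
\[
c^i_j=\#\{(a,b):\epsilon_a=1,\ \epsilon_b=0,\ \deg v_a<\deg v_b\},
\]
and \eqref{reldim} gives $c=\sum c^i_j$. Now $z^i_j$ is obtained from
$z^{i-1}_j$ by subtracting $1$ from the $d_{j,i}$ entries with
$\epsilon_a=1$, and $c^i_j$ vanishes exactly when these are the largest
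entries. We conclude that $c=0$ if and only if
\begin{equation}\label{greedy}
z^i_j=\delta_{d_{j,i}}(z^{i-1}_j)\quad\text{for all $i$ and $j$.}
\end{equation}
On every stratum we have $z^0_j=pz^e_{j-1}$. Thus \eqref{greedy} says that
$z=z^e_0$ lies in $\Fix$, and that the $z^i_j$ are the successive multisets met
in computing $T(z)$. We call them the \emph{trajectory} of~$z$.

In passing from $z^e_{j-1}$ to $z^e_j$, the smallest entry goes from $x$ to at
most $px$, and the largest goes from $x$ to at least $px-e$. By periodicity the
entries of $z$ lie in $[0,e/(p-1)]$, as stated in the introduction.

\subsection{Analysis of $\bar S$}\label{base}
By \ref{parahoric}, a point of $\bar S$ is a family of flags $P^i_{j,r}$ in
$\bar M(j,r)$, for $0\le i\le e$, of prescribed dimensions. The conditions are
that $P^{i-1}_{j,r}$ and $P^i_{j,r}$ be compatible, and that
$P^0_{j+1,pr}=\theta P^e_{j,r}$. Use powers of $\theta$ to move all the flags
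belonging to an orbit $o$ into one space. They then form a single sequence as
in \ref{defY}, and we obtain
\[
\bar S\cong\prod_oY(g_o).
\]
In particular $\bar S$ is projective. By \ref{paveY}, it is paved by affine
spaces when $M$ is semisimple. The same is then true of $S$, and this proves
Theorem~\ref{thm.pave}.

Suppose the positions form the trajectory of $z\in\Fix$. For $(j,r)\in o$,
exactly $m_o$ entries of $z^i_j$ are congruent to $r$; write them as
$t_1\le\dots\le t_{m_o}$. Let $J_o(z)$ be the set of $a$ such that
$t_a<t_{a+1}$ for every $i$ and every $(j,r)\in o$. This is the set $J$ of
\ref{defY} for the factor $Y(g_o)$. By \ref{compY} the stratum is non-empty,
and its set of components is
\begin{equation}\label{fiber}
\prod_o\Pi\bigl(g_o,J_o(z)\bigr).
\end{equation}

\subsection{Connected components}\label{components}
Build up $\tilde C$ one stratum at a time. Let $Z'\subset Z$ be two consecutive
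closed unions of strata, and $S=Z\setminus Z'$. If $c>0$, the $\ell$-adic
groups $H^0_c(S)$ and $H^1_c(S)$ vanish (for $\ell\ne p$), because $S$ is an
iterated affine bundle of relative dimension~$c$. Hence $H^0(Z)=H^0(Z')$, and
$\pi_0$ does not change. If $c=0$, then $S=\bar S$ is projective, so it is both
open and closed in $Z$, and its components are added to those of $Z'$.

Therefore every connected component of $\tilde C$ contains exactly one
component of one stratum with $c=0$. By \ref{strata} and \ref{base},
$\pi_0(C)$ is the disjoint union over $z\in\Fix$ of the sets \eqref{fiber}.
Each of these sets has one element if every $g_o$ has a single eigenvalue.
Theorem~\ref{thm.comp} is proved.

\subsection{An example}
Take $p=3$, $f=1$, $n=e=4$ and $\bd=(1,1,3,3)$, and let $M$ be irreducible of
type $\{\frac15,\frac25,\frac35,\frac45\}$. Here are two trajectories, with all
entries multiplied by~$5$:
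\begin{gather*}
(21,18,12,9),\ (18,16,12,9),\ (16,13,12,9),\ (11,9,8,7),\ (7,6,4,3);\\
(24,18,12,6),\ (19,18,12,6),\ (18,14,12,6),\ (13,9,7,6),\ (8,6,4,2).
\end{gather*}
In each line the first multiset is $3$ times the last. So $C$ is disconnected,
which is the phenomenon discovered in \cite{cn22}.

\section{Large Hodge types}

\subsection{Contact sets and positions}\label{contact}
Write $\sigma_b(z)$ for the sum of the $b$ smallest entries of~$z$. Let
$(\gamma_{j,b})_{j\in\bZ/f}$ be the unique solution of
$\gamma_{j,b}=p\gamma_{j-1,b}-h_{j,b}$. We claim that \emph{$b$ is in the
contact set of $L\in C$ if and only if $\sigma_b(z(L_j))=\gamma_{j,b}$ for
all~$j$, and that the contact set is locally constant on~$C$.}

The module $\bigwedge^bM$ is graded in the same way as $M$, and the least
degree of an element of $\bigwedge^bL_j$ is $\sigma_b(z(L_j))$. Define the
\emph{excess} of an element of $\bigwedge^bM_j$ to be its degree minus
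$\gamma_{j,b}$. Then $\Psi_b$ multiplies the excess by~$p$. Since $\Psi_b$
preserves $\bigwedge^bL$, no element of this lattice has negative excess. If
all have positive excess, $\Psi_b$ is topologically nilpotent on the lattice,
hence nilpotent modulo~$u$. If some $v$ has excess $0$, so do all its images
under $\Psi_b$. These occur in every $\bigwedge^bL_j$, and they are non-zero
modulo $u$. This proves the first assertion.

The existence of an element of excess $0$ is an open condition on~$L$. On the
other hand, $\Psi_b$ is an automorphism of the finite-dimensional space $W$ of
monomials of excess $0$. It has finite order $l$, because $k$ is algebraic
over~$\bF_p$. For $v$ as above, $\Psi_b^{lm}(v)$ tends to the leading term of
$v$ as $m\to\infty$. So the condition is equivalent to
$W\cap\bigwedge^bL\ne0$, which is closed. The claim follows.

\subsection{Blocks}\label{blocks}
Let $z\in\Fix$. We regard the entries along its trajectory as $n$ particles on
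a line, breaking ties in any way, and we continue the motion periodically. A
\emph{step} is an application of some $\delta_d$, and one cycle consists of $f$
dilations by $p$, each followed by $e$ steps. We have
\[
\sigma_b(\delta_d(z'))\le\sigma_b(z')-\max(0,d+b-n)
\]
for any multiset $z'$, with equality if and only if the $b$ lowest particles
before the step are still lowest after it. By \ref{contact}, the component
labelled by $z$ has $b$ in its contact set exactly when equality holds at every
step. We then call $b$ a \emph{contact} of~$z$. We also count $0$ and $n$ as
contacts, for which equality always holds.

If $b<b'$ are consecutive contacts, the particles of ranks $b+1,\dots,b'$,
counted from the bottom, form a \emph{block}. Its motion is periodic and does
not depend on the other particles: a step $\delta_d$ lowers those of its
members whose rank exceeds $n-d$. After the $j$-th group of steps, the sum of
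its entries is $\gamma_{j,b'}-\gamma_{j,b}$.

\subsection{Blocks have bounded diameter}\label{gaps}
A step either preserves the distance $x$ between two particles or replaces it
by $|x-1|$. So $\max(x,1)$ never increases in a step, and it is multiplied by
at most $p$ in a dilation.

Suppose that at some moment the gap between the particles of ranks $b$ and
$b+1$ exceeds $p^f$. Then throughout the preceding cycle each of the $b$
particles below this gap was at distance more than $1$ from each of the others.
Two such particles cannot change order in a step. Hence $b$ is a contact. It
follows that \emph{at every moment each block has diameter at most
$(n-1)p^f$.}

\subsection{Blocks contract}\label{contract}
Assume now that $\bd$ is large, and consider the block between $b$ and $b'$,
where $b'-b\ge2$. Call a step $\delta_d$ \emph{effective} if $n-b'<d<n-b$,
which means that it lowers the top particle of the block but not the bottom
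one. If there were no effective step, every step would move the block rigidly
and $b+1$ would be a contact. So there is one. By largeness there is then an
index $j$, which we may choose in terms of $b$, $b'$ and $\bd$ alone, such that
the $j$-th group contains at least $n^3p^f$ effective steps.

For each pair of particles in the block, count the positive integers that are
less than their distance, and let $\lambda$ be the total. No step increases
$\lambda$. An effective step decreases it unless the diameter of the block is
at most $1$, in which case $\lambda=0$. At the start of the $j$-th group we
have $\lambda\le n^3p^f$ by \ref{gaps}. Therefore \emph{at the end of the
$j$-th group the block has diameter at most~$1$.} For a block with one particle
this is true for every~$j$.

\subsection{Proof of Theorem \ref{thm.large}}
Since the composition factors of $M$ are isomorphic, Theorem~\ref{thm.comp}
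gives $\pi_0(C)=\Fix$. In view of \ref{contact}, it is enough to show that
$z\in\Fix$ is determined by its contacts.

The type $\tau(M)$ is a multiple of a single orbit of multiplication by $p^f$
on $\bZ_{(p)}/\bZ$. The reduction modulo $\bZ$ of a block of $z$ is stable
under this multiplication. So it is a multiple of the same orbit, and is
determined by the size of the block. Thus at the end of the $j$-th group, with
$j$ as in \ref{contract}, we know the sum of the block and its reduction
modulo~$\bZ$, and its diameter is at most~$1$.

These facts determine the block. To see this, list all the rational numbers
lying over the given classes in increasing order, with multiplicities. A
multiset of diameter at most $1$ with the given reduction consists of
consecutive terms of this list, and shifting it by one place changes its sum
by~$1$. By \ref{blocks} the block is then known at all times, and hence so
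is~$z$.

If $M$ is irreducible, $\tau(M)$ is one orbit with $n$ elements. There is then
only one block, so $\Fix$ has at most one element. This completes the proof.

\section{Flat deformation rings}\label{sec.galois}
In this section $p$ is odd.

\subsection{Review of Kisin's results}\label{review}
Let $\pi$ be a uniformizer of $K$, and let $K_\infty$ be obtained by adjoining a
compatible system of $p$-power roots of~$\pi$. Let $V$ be a flat representation
of $G_K$ over a sufficiently large finite field, and let $M$ be the
$\varphi$-module of $V(-1)|_{G_{K_\infty}}$, with scalars extended to~$k$. The
extension $K_\infty/K$ is totally wildly ramified. So if $V$ is tame then $M$
is tame, and their composition factors correspond.

A Barsotti--Tate lift $\rho$ of $V$, with coefficients in the ring of integers
$\mathcal O$ of a large $p$-adic field, has a Kisin module
$\fM=\bigoplus\fM_j$, which is free over $\mathcal O[[u]]$. Its reduction is a
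lattice $L(\rho)$ in~$M$. Let $\pi_{j,1},\dots,\pi_{j,e}$ be the images of
$\pi$ under the embeddings of $K$ that lie over~$j$. After inverting $p$, the
cokernel of the linearized Frobenius map into $\fM_j$ is killed by
$\prod_i(u-\pi_{j,i})$. We normalize the Hodge type of $\rho$ by letting
$d_{j,i}$ be the dimension of this cokernel at $\pi_{j,i}$. The Frobenius of
$(\fM/u\fM)[1/p]$ is the crystalline Frobenius of $\rho(-1)$; see
\cite{kisin06}.

Let $R$ be the reduced $p$-torsion-free quotient of the framed flat deformation
ring of $V$ that classifies lifts of Hodge type~$\bd$. We use the following
result of Kisin \cite[(2.3.8), (2.4.10)]{kisin09}, in which the special fiber
of the local model is identified by \cite{pr03}. \emph{The ring $R[1/p]$ is
regular, and $\rho\mapsto L(\rho)$ induces a bijection from the set of
irreducible components of $\Spec R$ onto $\pi_0(C)$.} Theorem~\ref{thm.comp}
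therefore lists the irreducible components of $\Spec R$ whenever $V$ is tame.

\subsection{Newton and Hodge polygons}\label{newton}
Let $\nu_1\le\dots\le\nu_n$ be the valuations of the eigenvalues of the $f$-th
power of Frobenius on $\fM_0/u\fM_0$, where $p$ has valuation~$1$. The Newton
and Hodge polygons meet above $b$ when
\begin{equation}\label{touch}
\nu_1+\dots+\nu_b=\frac1e\sum_jh_{j,b}.
\end{equation}
Replacing $K$ by a finite extension multiplies both sides by the residue degree
of the extension, so it does not affect this condition.

The $b$-th exterior power of the Frobenius map into $\fM_j$ is divisible by the
monic polynomial
\[
\prod_i(u-\pi_{j,i})^{\max(0,\,d_{j,i}+b-n)}.
\]
The quotient reduces to $\Psi_b$ modulo the maximal ideal of~$\mathcal O$. If
instead we put $u=0$ and compose over all $j$, we get an integral matrix. The
least valuation of its eigenvalues is the left side of \eqref{touch} minus the
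right side. Hence \emph{\eqref{touch} holds if and only if $b$ lies in the
contact set of $L(\rho)$.}

\subsection{Proof of Theorem \ref{thm.galois}}
The $\varphi$-module of a trivial representation is tame. So (1) implies (2),
by \ref{review}, \ref{contact} and \ref{newton}.

For the converse, first enlarge $K$ so that both reductions become trivial. Let
$f$ be the residue degree of the new field, and make a further totally ramified
extension of degree at least $n^3p^f$. This repeats each $d_{j,i}$ at least
$n^3p^f$ times, so the Hodge type becomes large. By (2) and \ref{newton}, the
lattices $L(\rho)$ and $L(\rho')$ have the same contact set. They lie in one
component of $C$ by Theorem~\ref{thm.large}, and (1) follows from
\ref{review}.

\section{Wild ramification}
In this section $p$ is odd and $f=1$. We prove Theorem~\ref{thm.wild} for a
non-empty projective variety~$X$.

\subsection{A linear presentation of $X$}\label{quiver}
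We use the construction behind Reineke's theorem on quiver Grassmannians
\cite{reineke13}. Embed $X$ in a projective space $\mathbf P(B)$ in such a way
that it spans $B$ and is cut out by quadrics. Put $m=\dim B$, and let
$A\subset B\otimes B$ be the span of the $v\otimes v$ with $kv\in X$. Let
$\alpha_1,\dots,\alpha_m:A\to B$ be the contractions with a basis of $B^*$.
Their kernels have zero intersection and their images span~$B$. A symmetric
tensor whose contractions all lie in $kv$ is a multiple of $v\otimes v$.
Therefore
\[
X\cong\{(l,l')\in\mathbf P(A)\times\mathbf P(B):
\alpha_s(l)\subset l'\text{ for all }s\}.
\]

\subsection{The $\varphi$-module}
Extend each $\alpha_s$ by zero on $B$. Put $M=(A\oplus B)\otimes F$, and define
\[
\Phi(v)=v+\sum_{s=1}^mu^{1-ps}\alpha_s(v)\qquad(v\in A\oplus B).
\]
Let $n=\dim A+m$ and $c=(p-1)m$, and take $e=2c$. Let $\bd$ consist of $c$
copies of $\dim A-1$ and $c$ copies of $n-1$, so that
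$\mu=((2c)^{\dim A-1},c^m,0)$. For $(l,l')\in X$ put
\[
L(l,l')=\fo\,l'+u^m\fo\,(l\oplus B)+u^{2m}\fo\,(A\oplus B).
\]
Using $\alpha_s(l)\subset l'$, we find that $\Phi L(l,l')$ is given by the same
formula with $u^m$ replaced by $u^{pm}$. Hence $L(l,l')\in C$. The lines $l$
and $l'$ can be read off from the lattice, so we have a closed embedding
$X\to C$.

\subsection{The image is open}
Let $U$ be the set of $L\in C$ that have $\Phi$-stable direct summands
$L'\subset L''$ with the following properties: $L'$ has rank $1$ and
$\Phi L'=L'$, while $L/L''$ has rank $\dim A-1$ and
$\Phi(L/L'')=u^e(L/L'')$. These are the largest ranks of multiplicative and
\'etale parts that $\mu$ allows. Such ranks are locally constant
\cite[(1.2.11), (2.4.14)]{kisin09}, so $U$ is open and closed in~$C$. It
contains $X$, and we will show that $U=X$.

Let $L\in U$. The module $L/\Phi L$ is killed by $u^e$, and its quotient coming
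from $L/L''$ is free over $\fo/u^e$. So that quotient splits off, and the
inequality $\inv\le\mu$ forces $\Phi(L''/L')=u^c(L''/L')$. As $p-1$ divides
$c$, each of the three graded pieces of $L$ is a multiple of a lattice $Q_0$
with $\Phi Q_0=Q_0$. Hence the graded pieces of the flag
$M'\subset M''\subset M$ spanned by $L'\subset L''\subset L$ are unramified.

All our objects are defined over a finite field, so Fontaine's equivalence
applies. It takes $M$ to the space $A\oplus B$, with a Galois element $\sigma$
acting by $1+\sum\chi_s(\sigma)\alpha_s$. Here the $\chi_s$ are, up to sign,
the Artin--Schreier characters of the $u^{1-ps}$, which are linearly
independent on inertia. So our flag comes from a flag in $A\oplus B$ that is
stable under the $\alpha_s$, and on whose graded pieces they vanish. By
\ref{quiver} it has the form $l'\subset l\oplus B\subset A\oplus B$, with
$(l,l')\in X$.

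Put $\tilde L=L(l,l')$. We use two facts about a lattice $Q_0$ with
$\Phi Q_0=Q_0$, and any other lattice $Q$ in the same space. If
$\Phi Q\subset Q$ then $Q\subset Q_0$, since $\Phi$ multiplies the order of a
pole by~$p$. Dually, if $Q\subset\Phi Q$ then $Q_0\subset Q$. In particular
$Q_0$ is unique, so $L$ and $\tilde L$ have the same graded pieces.

The lattice $(L''+\tilde L'')\cap M'$ is $\Phi$-stable, so it equals $L'$ by
the first fact. Hence $L''=\tilde L''$. The image $Q$ of $L\cap\tilde L$ in
$M/M''$ satisfies $Q\subset u^{-e}\Phi Q$, so it equals $L/L''$ by the second
fact, applied to $u^{-e}\Phi$. Hence $L=\tilde L$. Thus $U=X$, and
Theorem~\ref{thm.wild} is proved.

\end{document}
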